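\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}\newtheorem*{remark}{Remark}

\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\oO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fa}{\mathfrak{a}}
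\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\HC}{\mathrm{H}}
\newcommand{\la}{\lessapprox}

\begin{document}
\title{Mixing of all orders in $\mathrm{Bun}_2$ over every finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi:C\to Y$ be a double cover of curves over $\F_q$. Line bundles $M_1,\dots,M_r$ on $C$ give a measure on $r$-tuples of rank two bundles on $Y$, namely the law of $(\pi_*(L\otimes M_i))_i$ for a random line bundle $L$. For $Y=\PP^1$ and $r=2$, Shende and Tsimerman conjectured what the limits of these measures are as the genus $g$ of $C$ grows. By a theorem of Sawin, their conjecture holds for odd $q>28^4$.

We prove it over every finite field, including those of characteristic two. More generally we prove mixing for every base curve, every number of factors and every level. The error is exponentially small in the minimum of $g/\log g$ and the distances between the $M_i$.

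The proof uses no bound for Betti numbers. A failure of mixing would force one pushforward nearly to determine another at many split places. We rule this out by counting points on conics.
\end{abstract}

\maketitle

\section{Introduction}

Let $Y$ be a smooth projective geometrically connected curve over $\F_q$, with function field $k$ and adeles $\A$. Put $G=\PGL_2$, and give $X_G=G(k)\backslash G(\A)$ its invariant probability measure $\mu$. Its quotient by $K=\prod_vG(\oO_v)$ is the set $\Bun_2(Y)$ of rank two bundles up to twist, and we call the image of $\mu$ the natural measure.

By a double cover we mean a separable map $\pi:C\to Y$ of degree two, with $C$ smooth, projective and geometrically connected of genus $g\ge2$. It defines a rank one torus $T\subset G$. The orbit $X_T=T(k)\backslash T(\A)$ equidistributes as $g\to\infty$, in analogy with Duke's theorem \cite{Du,ST,Sae}. The mixing conjecture of Michel and Venkatesh \cite{MV} asks whether distant translates along this orbit become independent.

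To say this geometrically, let $\Gamma=\Pic(C)/\pi^*\Pic(Y)$. For $M\in\Gamma$, let $d(M)$ be the least degree of an effective divisor in the class $M$. Then $d(M)=d(M^{-1})\le g+1$, and $d$ is subadditive. For $\mathbf M=(M_1,\dots,M_r)$, let $\mu_{C,\mathbf M}$ be the image of the uniform measure under
\begin{eqnarray*}
\Gamma&\to&\Bun_2(Y)^r\\
L&\mapsto&(\pi_*(L\otimes M_1),\dots,\pi_*(L\otimes M_r)).
\end{eqnarray*}
There are two obstructions to independence. First, the image satisfies $\det V_i/\det V_j=\Nm(M_i/M_j)$ in $\Pic(Y)/2$. We write $\mu^{\rm ind}_{\mathbf M}$ for the product of the natural measures, conditioned on these equations. Second, if $d(M_i/M_j)$ is small then $V_i$ and $V_j$ are related by a short Hecke correspondence. For an effective divisor $Z$ on $Y$, the Hecke measure $\mu_Z$ is the law of $(V,W)$, where $V$ has the natural distribution and $W\subset V$ is uniformly chosen subject to $V/W\cong\oO_Z$.

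\begin{conj}[Shende--Tsimerman {\cite[Conjecture 1.2]{ST}}]\label{conj}
Let $C_i\to\PP^1$ be double covers with genera tending to infinity, and let $\mathbf M_i=(\oO,L_i)$. If $d(L_i)\to\infty$, then a subsequence of the $\mu_{C_i,\mathbf M_i}$ converges to the product of the natural measures, conditioned on the parity of $\deg V_1-\deg V_2$. Otherwise, along a subsequence the $L_i$ are represented by effective divisors $D_i$ with $\pi_*D_i=Z$ constant, and the measures converge to $\mu_Z$.
\end{conj}

The approach of \cite{ST} is cohomological. It reduces the conjecture, for large $q$, to an exponential bound for the Betti numbers of an intersection of two translated theta loci. Sawin \cite{Saw}, with an appendix by Tsimerman, proved this bound in odd characteristic, and so obtained the conjecture for odd $q>28^4=614656$. The method needs $q$ large, since the weights of Frobenius must overcome the Betti numbers.

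Another line of work, over $\Q$, goes back to Linnik \cite{Li}. Ellenberg, Michel and Venkatesh \cite{EMV} treated shifts which are not too large, given a fixed split prime. Khayutin \cite{Kh} treated all shifts, given two fixed split primes and no Siegel zeros. Blomer, Brumley and Khayutin \cite{BBK} obtained a logarithmic rate under GRH for the discrete spectrum; note that $\Bun_2(\PP^1)$ carries no cusp forms. See \cite{BBR} for the companion problem with two different groups. Very recently Kim \cite{Ki} proved the conjecture for pairs over $\Q$ with no splitting hypothesis, in qualitative form.

Our results hold for every $q$. Below, $\|\cdot\|$ is the total variation norm.

\begin{theorem}\label{thm:bun}
Fix $Y$ and $r\ge2$. There is $c>0$ such that, for every double cover of genus $g$, every $\mathbf M\in\Gamma^r$ and every $\varepsilon>0$,
\[
\|\mu_{C,\mathbf M}-\mu^{\rm ind}_{\mathbf M}\|\ll_{Y,r,\varepsilon}q^{-cg/\log g}+q^{-(2^{1-r}-\varepsilon)d},\qquad d=\min_{i\ne j}d(M_i/M_j).
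\]
\end{theorem}

For pairs, the second term is entirely due to a Hecke measure.

\begin{theorem}\label{thm:pair}
Fix $Y$. There is $c>0$ such that, for every double cover of genus $g$, every $M\in\Gamma$, and every effective divisor $D$ of least degree in the class $M$,
\[
\|\mu_{C,(\oO,M)}-\mu_{\pi_*D}\|\ll_Y q^{-cg/\log g}.
\]
\end{theorem}

\begin{corollary}\label{cor:conj}
Conjecture \ref{conj} holds over every finite field.
\end{corollary}

Theorem \ref{thm:bun} is the unramified case of an adelic statement. For an effective divisor $m$ on $Y$, let $K(m)\subset K$ be the principal congruence subgroup. A \emph{test of level $m$} is a function $f:X_G/K(m)\to[-1,1]$. Let $\Pi f$ be the conditional expectation of $f$ given the determinant in $\A^\times/k^\times\A^{\times2}$. For $s\in T(\A)$, let $d(s)$ be the value of $d$ on its class in $\Gamma$. We give $X_T$ its Haar probability measure.

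\begin{theorem}\label{thm:adelic}
Fix $Y$ and $r\ge2$. There is $c>0$ with the following property. Let $C\to Y$ be a double cover of genus $g$, let $s_1,\dots,s_r\in T(\A)$, and put $d=\min_{i\neq j}d(s_i/s_j)$. If $f_1,\dots,f_r$ are tests of level $m$ with $\deg m\le cg$, then
\[
\int_{X_T}\prod_if_i(ts_i)\,dt-\int_{X_G}\prod_i\Pi f_i(xs_i)\,d\mu(x)\ll_{Y,r,\varepsilon}q^{-cg/\log g}+q^{3r\deg m-(2^{1-r}-\varepsilon)d}.
\]
\end{theorem}

The decay in $d$ cannot be faster than exponential. On $\PP^1$, the splitting types of $\pi_*L$ and $\pi_*(L\otimes M)$ differ by at most $d(M)$, so the error in Theorem \ref{thm:bun} is $\gg q^{-d}$. On the other hand, one would like to have $q^{-cg}$ in place of $q^{-cg/\log g}$, and we do not prove this. The method of \cite{ST,Saw} does give such an error for pairs on $\PP^1$, when $q$ is odd and large and $d$ is a large enough fraction of $g$. Our loss comes from the fact that a divisor of degree $g$ has only $\exp(O(g/\log g))$ subdivisors.

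\vspace{2mm}
We describe the proof. The integral over $X_T$ is unchanged if we average the integrand over all products of $\asymp g/\log g$ small split places. We show by induction on $r$ that this average is small on most of $X_T$. Suppose not, and take a further split place $\fp$, of degree $\asymp g/\log g$. Translation by $\fp$ moves each of the $r$ bundles in some direction in the tree below $\fp$. By the inductive hypothesis, different directions for the last bundle give nearly orthogonal averages. So the direction of the first bundle determines that of the last, up to a short list. Using $\asymp\log g$ such places at once, we find many pairs of line bundles which agree modulo a large divisor $\fn$, both before and after the shift. A direct count shows that there are not so many.

The outer scheme, in which one averages over products of split primes and plays the exceptional set against a count of close pairs, is that of Kim \cite{Ki}. It descends from Linnik's method \cite{Li,EMV,ELMV}. Counting close pairs of joint orbits through their cross pairings is an idea of Kim, Wieser and Yang \cite{KWY}. Two steps here are different. The induction replaces the high moments of \cite{Ki}, and this is what gives both the rate and the case of $r$ factors. And we count on average over $\fn$, which reduces the count to conics and works in every characteristic. The only deep inputs are Weil's Riemann hypothesis for curves and the Ramanujan conjecture for $\PGL_2$ over $k$, proved by Drinfeld.

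The paper is arranged as follows. Section \ref{sec:geom} counts line bundles with isomorphic pushforwards. Section \ref{sec:avg} contains the induction. In Section \ref{sec:eq} we deduce the statements above. Appendix \ref{app} collects the standard adelic facts that we use.

\section{Geometry of line bundles with isomorphic pushforwards}\label{sec:geom}

\subsection{Divisors on a double cover}

\begin{notation}
Implied constants may depend on $Y$, and $g$ is always large. We write $U\la V$ if $U\ll_\varepsilon q^{\varepsilon g}V$ for every $\varepsilon>0$. For a place $v$ we put $q_v=q^{\deg v}$.

Let $E=\F_q(C)$, and denote the involution by a bar. Let $R$ be the different and $\Delta=\pi_*R$ the discriminant, so that $\deg\Delta=2g+2-4g_Y$. We write $\Gamma$ additively in this section, and $[D]$ for the class of a divisor; note that $[\bar D]=-[D]$. A \emph{split divisor} is a sum of split places of $C$ lying over distinct places of $Y$.
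\end{notation}

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item An effective divisor of degree $O(g)$, on $Y$ or on a curve of degree two over $Y$, has $\la1$ effective subdivisors. The curve $C$ has $\la q^j$ effective divisors of degree $j=O(g)$.
\item If $q^j\ge g^3$, then at least $q^j/2j$ split places of $C$ have degree $j$ and do not lie over a given effective divisor of degree $\le g$.
\item We have $q^g\la|\Gamma|\la q^g$ and $|\Gamma[2]|\la1$.
\item Each class of $\Gamma$ contains $O(q^{j/2})$ effective divisors of degree $j\le\deg\Delta$.
\item Let $0\le n\le g$. There are $\la q^{3g-2n}$ pairs of effective divisors of degree $\deg\Delta-n$ on $C$ whose difference has a given class in $\Pic(C)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The number of subdivisors of $\sum n_vv$ is $\prod(n_v+1)$. We have $n_v+1\le q_v^{\varepsilon n_v}$ except at $O_\varepsilon(1)$ places, each of which contributes $O(g)$. For the second claim, $Y$ has $O(q^j)$ effective divisors of degree $j$, and $D\le\pi^*\pi_*D$.

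(2) By Weil's theorem $C$ has $q^j/j+O(gq^{j/2}/j)$ places of degree $j$. Of these, $O(q^{j/2}+g)$ are inert, ramified or excluded.

(3) We have $|\Gamma|\asymp|\Pic^0(C)|$. Every class of degree $g$ is effective, so (1) gives the upper bound. A class of degree $2g$ contains at most $q^{g+1}$ effective divisors, so (2) gives the lower bound.

Since $D-\bar D=2D-\pi^*\pi_*D$, the homomorphism $[D]\mapsto D-\bar D\in\Pic(C)$ sends $\Gamma[2]$ into the bounded group $\pi^*\Pic^0(Y)$. On its kernel $D-\bar D=\dv u$ with $\Nm u\in\F_q^\times$, and on a subgroup of index at most two we may take $\Nm u=1$. By Hilbert 90, $D$ is then equivalent to an invariant divisor. Modulo pullbacks, an invariant divisor is a sum of distinct ramified places, and there are $\la1$ such sums.

(4) A class contains $O(1)$ line bundles of degree $j$. By Clifford's theorem and Riemann--Roch, each has $h^0\le j/2+2$.

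(5) Put $\ell=\deg\Delta-n$. By Cauchy--Schwarz the count is at most $\sum q^{2h^0(L)}$, summed over effective $L$ of degree $\ell$. Let $\mathcal N\subset\pi_*L$ be a line subbundle of maximal degree $e\ge0$. The quotient has degree $e'=\ell-\frac12\deg\Delta-e$. If $e'\ge0$ then $h^0(L)\le\ell-g+O(1)$, and these $L$ contribute $\la q^{2\ell-g}$. If $e'<0$ then $h^0(L)\le e+1$, and $L\otimes\pi^*\mathcal N^{-1}$ is effective of degree $\ell-2e$. For each $e$ there are $\la q^{\ell-2e}$ such $L$, so they contribute $\la q^\ell$. Both terms are $O(q^{3g-2n})$.
\end{proof}

\subsection{Matches}

We regard $\oO_C(D)$ as a subsheaf of the constant sheaf $E$.

\begin{definition}
A \emph{match} $\varphi:D\to D'$ is a $k$-linear automorphism of $E$ which carries $\pi_*\oO_C(D)$ onto $\pi_*\oO_C(D')$. For a split divisor $\fn$, it is an \emph{$\fn$-match} if it is also a match $D-\fn\to D'-\fn$. Two classes of $\Gamma$ are \emph{$\fn$-close} if they have representatives joined by an $\fn$-match.
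\end{definition}

A match satisfies $\dv(\det\varphi)=\pi_*(D-D')$, so $\deg D=\deg D'$. It remains a match if we add the same pullback to $D$ and $D'$. Composing it with multiplications by $E^\times$ changes $D$ and $D'$ by principal divisors. Fix a set $\mathcal D$ of divisors representing $\Pic^0(Y)$. It follows that if $[D],[D']$ are $\fn$-close and $\deg D=\deg D'$, there is an $\fn$-match $D\to D'+\pi^*D_0$ with $D_0\in\mathcal D$.

Every $k$-linear map $E\to E$ is uniquely of the form $\varphi(x)=ax+b\bar x$ with $a,b\in E$, and $\det\varphi=\Nm a-\Nm b$. We call a match \emph{degenerate} if $ab=0$. In that case $[D']=\pm[D]$, and $D,D'$ determine $\varphi$ up to $O(1)$ choices. To a nondegenerate match we attach
\[
\fa=\dv a+D'-D+R,\qquad \fb=\dv b+D'-\bar D+R,\qquad \xi=\frac{\Nm b}{\det\varphi}\in k\setminus\{0,-1\}.
\]

\begin{lemma}\label{lem:match}
\begin{enumerate}
\item If $x\mapsto ax+b\bar x$ carries $\pi_*\oO_C(D)$ into $\pi_*\oO_C(D')$ near a place $v$ of $Y$, then above $v$ we have $a\in\oO_C(D'-D+R)$ and $b\in\oO_C(D'-\bar D+R)$.
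\item For a nondegenerate match, $\fa$ and $\fb$ are effective, and
\[
\dv\xi=\pi_*\fb-\Delta,\qquad\dv(1+\xi)=\pi_*\fa-\Delta.
\]
For a nondegenerate $\fn$-match, $\fb\ge\fn$.
\item Given $\xi$, there are $\la1$ possibilities for $(\fa,\fb,[D],[D'],\fn)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\oO_{E,v}=\oO_v[\omega]$, so that $\omega-\bar\omega$ generates the different. Part (1) follows from the identities
\begin{equation}\label{eq:omega}
\varphi(\omega x)-\bar\omega\varphi(x)=(\omega-\bar\omega)ax,\qquad \omega\varphi(x)-\varphi(\omega x)=(\omega-\bar\omega)b\bar x.
\end{equation}
So $\fa,\fb\ge0$. The formulas in (2) follow from $\dv(\det\varphi)=\pi_*(D-D')$ and $1+\xi=\Nm a/\det\varphi$. Applying (1) to $D-\fn\to D'-\fn$ gives $\fb-\fn+\bar\fn\ge0$, and $\fn,\bar\fn$ are disjoint.

By (2) and Lemma \ref{lem:basic}(1), $\xi$ leaves $\la1$ choices for $\fa$, $\fb$ and $\fn$. These determine $[D']-[D]$ and $[D']+[D]$. We conclude since $|\Gamma[2]|\la1$.
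\end{proof}

The following is a version of Linnik's basic lemma.

\begin{proposition}\label{prop:linnik}
Let $\fn$ be a split divisor of degree $n\le g$. Let $D,D'$ run over a set of representatives for $\Gamma$, and $D_0$ over $\mathcal D$. The total number of $\fn$-matches $D\to D'+\pi^*D_0$ is $\la q^{2g-n}$.
\end{proposition}

\begin{proof}
There are $\la q^g$ degenerate ones. For the others $\xi\in\HC^0(Y,\Delta-\pi_*\fn)$, a set of size $O(q^{2g-n})$. Apply Lemma \ref{lem:match}(3), noting that $D,D',D_0,\fa,\fb$ determine $a$ and $b$ up to $\F_q^\times$.
\end{proof}

\subsection{Points on conics}

\begin{lemma}\label{lem:conic}
Let $F\in k[x,y]$ have degree two and nonzero coefficient of $x^2$, and suppose it vanishes identically on no line in $k^2$. Let $D_1,D_2$ be divisors on $Y$ with $0\le\deg D_i=O(g)$. Then $F$ has $\la q^{\deg D_2/2}$ zeros in $\HC^0(D_1)\times\HC^0(D_2)$, uniformly in $F$.
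\end{lemma}

\begin{proof}
Rescaling $x$ and $y$, we may assume that the positive and negative parts of the $D_i$ have degree $O(g)$. Call a function \emph{small} if its polar divisor has degree $O(g)$. We may assume that there are at least five zeros, and after a translation that one is the origin. No three are collinear, so five of them determine $F$ up to a scalar. As in \cite{HB}, it follows by Cramer's rule that $F$ has small coefficients once it is made monic in $x$. Write
\[
F=(x-\alpha y)(x-\alpha'y)+F_1
\]
with $F_1$ a linear form, and let $k'=k(\alpha)$. Since $F$ vanishes on no line, $F_1$ is nonzero and is not proportional to $x-\alpha y$ or $x-\alpha'y$. All the coefficients appearing below are small.

Suppose $\alpha\ne\alpha'$. Then $F=zz'-c_1c_2$, where $z=x-\alpha y-c_1$, $z'=x-\alpha'y-c_2$ and $c_1c_2\neq0$. At our zeros, the poles of $z,z'\in k'$ are bounded by a fixed effective divisor $Z$ of degree $O(g)$. So $\dv z+Z$ is an effective subdivisor of $\dv(c_1c_2)+2Z$. This leaves $\la1$ choices for $z$, and $z$ determines $(x,y)$.

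Suppose $\alpha=\alpha'$. With $s=x-\alpha y$, the equation reads
\[
s(s+c_1)=c_2y,\qquad c_2\neq0.
\]
If $\alpha\in k$, put $Z=D_2-\dv c_2$. At each place $v$, one of $s$ and $s+c_1$ has order at least $-\lfloor Z_v/2\rfloor$. Outside the support of $Z$ and the poles of $c_1$, both do. Sort the zeros into $\la1$ classes according to which alternative holds at the remaining places. Two values of $s$ in one class differ by an element of $\HC^0(\lfloor Z/2\rfloor)$. This space has at most $q^{1+\deg D_2/2}$ elements, and $s$ determines $(x,y)$.

If $\alpha\notin k$, then the characteristic is two and $k'=k^{1/2}$, so the divisors pulled back from $Y$ are exactly the even ones. Discard the at most two zeros with $y=0$, and put
\[
z=x/y-\alpha=c_2/(s+c_1).
\]
By the second expression, the zeros of $z$ lie in a fixed set of places of total degree $O(g)$. By the first, its poles have even order except at the poles of $\alpha$. So $\dv z$ takes $\la1$ values modulo pullbacks. As $\Pic^0(Y)$ is finite, the coset $zk^\times$ takes $\la1$ values. This coset determines $x/y$, and a line through the origin contains at most one further zero.
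\end{proof}

\subsection{Pairs of matches}

For two classes to be $\fn$-close has probability about $q^{-n}$. We now show that, on average over $\fn$, it is much rarer for them to be close also after a distant shift.

\begin{theorem}\label{thm:count}
Let $M$ be a divisor on $C$ and let $n\le0.9g$. Consider the triples $(\fn,[D],[D'])$, with $\fn$ split of degree $n$, such that $[D]$ is $\fn$-close to $[D']$ and $[D+M]$ is $\fn$-close to $[D'+M]$. Their number is
\[
\la q^{g+n}+q^{3g-5n/4}+q^{2g-d(M)/4}.
\]
\end{theorem}

\begin{proof}
For each triple choose representatives and $\fn$-matches
\[
\varphi_1:D\to D',\qquad\varphi_2:D+M\to D'+M',\qquad M'=M+\pi^*D_0,\quad D_0\in\mathcal D.
\]
We may fix $D_0$. If either match is degenerate, then $[D]$ leaves three choices for $[D']$, and these triples number $\la q^{g+n}$. Otherwise, write $a_i,b_i,\fa_i,\fb_i,\xi_i$ for the invariants of $\varphi_i$, and $\delta_i=\det\varphi_i$. By Lemma \ref{lem:match}(3) it suffices to count the values of $\xi=\xi_1$.

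\vspace{2mm}\noindent{\bf Case 1:} $\xi_1\neq\xi_2$. Put $\beta=b_2/b_1$ and $\zeta=\delta_2/\delta_1$. Then
\[
\dv\beta=(\fb_2-\fn)-(\fb_1-\fn)+\bar M-M',\qquad\dv\zeta=\pi_*(M-M').
\]
The divisors $\fb_i-\fn$ are effective of degree $\deg\Delta-n$. By Lemma \ref{lem:basic}(5), there are $\la q^{3g-2n}$ possibilities for $(\fb_1-\fn,\beta,\zeta)$. We fix one, and show that it allows $\la q^{3n/4}$ values of $\xi$.

The ratio $\rho=\xi_2/\xi_1=\Nm\beta/\zeta$ is now fixed, and $\rho\neq0,1$. Also $\xi\in\HC^0(Y,Z)$, where $Z=\Delta-\pi_*(\fb_1-\fn)$ is fixed of degree $n$. The element $A=a_2\bar a_1/\delta_1$ satisfies
\begin{equation}\label{eq:quadric}
\Nm A=\zeta(1+\xi)(1+\rho\xi).
\end{equation}
This quadric in $E\oplus k$ contains no line. Indeed, on a line with $\xi$ constant, the leading coefficient of $\Nm A$ is nonzero. On any other line the right side has two distinct zeros. The affine function $A$ vanishes at both, hence identically, which is absurd.

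We have $\varphi_1^{-1}(x)=(\bar a_1x-b_1\bar x)/\delta_1$. So for $y\in E$, the $E$-linear part of $x\mapsto\varphi_2(y\varphi_1^{-1}(x))$ is multiplication by $Ay-\xi\beta\bar y$. If $y$ is a local section of $\pi_*\oO_C(M)$, this map locally carries $\pi_*\oO_C(D')$ into $\pi_*\oO_C(D'+M')$. By Lemma \ref{lem:match}(1),
\begin{equation}\label{eq:integral}
y\mapsto Ay-\xi\beta\bar y\quad\text{carries }\pi_*\oO_C(M)\text{ into }\pi_*\oO_C(M'+R).
\end{equation}
The pairs $(A,\xi)\in E\oplus k$ which locally satisfy \eqref{eq:integral} and $\xi\in\oO_Y(Z)$ form a rank three bundle $\cW$ on $Y$. We must count its global sections satisfying \eqref{eq:quadric}.

The subbundle $\xi=0$ is $\pi_*\oO_C(R+\pi^*D_0)$. The trace maps it onto $\oO_Y(D_0)$, with kernel a line bundle $\cW_1$ of degree $\frac12\deg\Delta$. So $\cW/\cW_1$ is an extension of a line bundle of degree at most $n$ by one of degree zero. Let $\cW_2\subset\cW/\cW_1$ be a line subbundle of maximal degree $e$, and let $e'$ be the degree of the quotient. Then
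\[
0\le e\le n,\qquad e+e'\le n,\qquad e'\le e+2g_Y,
\]
the last by Riemann--Roch and the maximality of $e$. Since $\deg\cW_1-e>2g_Y-2$, the preimage of $\cW_2$ in $\cW$ splits as $\cW_1\oplus\cW_2$. Hence $\HC^0(\cW)$ is a union of $O(q^{\max(e',0)})$ cosets of $\HC^0(\cW_1)\oplus\HC^0(\cW_2)$. On each coset \eqref{eq:quadric} is a conic satisfying the hypotheses of Lemma \ref{lem:conic}, because $\Nm A$ is nonzero in the direction of $\cW_1$. The number of solutions is therefore $\la q^{e/2+\max(e',0)}\ll q^{3n/4}$.

\vspace{2mm}\noindent{\bf Case 2:} $\xi_1=\xi_2$. Now $b_1/a_1$ and $b_2/a_2$ have the same norm. By Hilbert 90, $b_2/a_2=(b_1/a_1)\bar u/u$ for some $u\in E^\times$, and then $\varphi_1(ux)=(a_1u/a_2)\varphi_2(x)$. So $\varphi_1$ is also a match $D+Z\to D'+Z'$, for some $Z,Z'$ with $[Z]=[Z']=[M]$. Adding a pullback to both, we may assume that $Z$ is effective and contains no nonzero effective pullback. Comparing determinants and using Lemma \ref{lem:match}(2), we get
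\[
\pi_*Z=\pi_*Z',\qquad\fa_1+Z'-Z\ge0,\qquad\fb_1+Z'-\bar Z\ge0.
\]
Let $v$ be a place of $Y$. If $v$ is not split, or does not occur in $\pi_*\fa_1$, it follows that $Z'=Z$ above $v$. If $v$ is split and occurs in $\pi_*\fa_1$, then $1+\xi$ vanishes at $v$. So $\xi$ is a unit there, $v$ does not occur in $\pi_*\fb_1$, and $Z'=\bar Z$ above $v$.

Let $Z_1$ be the part of $Z$ above places of the second kind, and $Z_2=Z-Z_1$. Then $Z'=\bar Z_1+Z_2$, so $[Z_1]\in\Gamma[2]$ and $[Z_2]\in[M]+\Gamma[2]$. The inequalities give $\fa_1\ge Z_1$, and $\fb_1\ge\bar Z_2$ at the split places. The latter holds also at a ramified place $\fp$ of $Z$, which has multiplicity one. To see this, take $\omega$ in \eqref{eq:omega} to be a uniformizer at $\fp$. Locally $\varphi_1$ carries $\omega\oO_C(D)$ into $\omega\oO_C(D')$, and the second identity gives $\fp\le\fb_1$. Thus
\[
1+\xi\in\HC^0(\Delta-\pi_*Z_1),\qquad\xi\in\HC^0(\Delta-\pi_*Z_2).
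\]
One of the $Z_i$ has degree $j$ with $d(M)/2\le j\le\deg\Delta$. By Lemma \ref{lem:basic}(3) and (4) there are $\la q^{j/2}$ choices for it, and each allows $O(q^{2g-j})$ values of $\xi$. Summing over $j$ gives $\la q^{2g-d(M)/4}$.
\end{proof}

\section{Averages over split places}\label{sec:avg}

We now use the notation and the facts (A1)--(A6) of Appendix \ref{app}. We write $uf$ for the function $x\mapsto f(xu)$, and $\nu$ for the Haar probability measure on $X_T$.

\subsection{Decay of correlations}

\begin{lemma}\label{lem:decay}
Let $f_1,\dots,f_r$ be tests of level $m$. Let $u_1,\dots,u_r\in G(\A)$ be such that, for each $v$, the vertices $u_{i,v}K_v$ lie on a geodesic. Let $I\sqcup I'$ be a partition of $\{1,\dots,r\}$ into nonempty sets, and let $e_v$ be the number of edges separating the vertices indexed by $I$ from those indexed by $I'$. Put $\Phi=\prod_Iu_if_i$ and $\Phi'=\prod_{I'}u_if_i$. Then, everywhere on $X_G$,
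\[
|\Pi(\Phi\Phi')-\Pi\Phi\cdot\Pi\Phi'|\le\prod_{v:\,e_v>0}3\,q_v^{3rm_v}(e_v+1)q_v^{-e_v/2}.
\]
\end{lemma}

\begin{proof}
The function $\Phi$ is invariant under $U=\bigcap_Iu_iK(m)u_i^{-1}$, and $\Phi'$ under the analogous group $U'$. Take a basis adapted to an apartment containing all the vertices at $v$. Then $U_v\cap U_v'$ contains $\mathrm{diag}(z,1)$ for every unit $z\equiv1$ modulo $m$. So $\Pi\Phi$, $\Pi\Phi'$ and $\Pi(\Phi\Phi')$ are constant on each fibre $X'$ of the map $X_G\to\mathcal C_m$ of (A5).

On $X'$, the difference to be bounded is $\langle\psi,\psi'\rangle/\mu(X')$, where $\psi=1_{X'}(\Phi-\Pi\Phi)$ and similarly for $\psi'$. These functions lie in $\ker\Pi$, have norm at most $\mu(X')^{1/2}$, and are invariant under $U$ and $U'$ respectively. Write $P_U$ for the Haar probability measure of a compact group $U$. Operators at different places commute. By (A6), it therefore suffices to bound the norm of $P_{U'_v}*P_{U_v}$ in the regular representation of $G(k_v)$, for each $v$ with $e_v>0$.

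The two sets of vertices span segments at distance $e_v$. Let $V,V'$ be the pointwise stabilizers of these segments, and $L,L'$ the stabilizers of their nearest endpoints. We have $[V:U_v][V':U_v']\le q_v^{3rm_v}$. The measures $P_{V'}*P_V$ and $P_{L'}*P_L$ are uniform on the sets $V'V\subset L'L$. If the segments have lengths $j,j'$, the ratio of the volumes of these sets is
\[
\frac{[L:V][L':V']}{[L\cap L':V\cap V']}\le\frac{(1+q_v^{-1})^2q_v^{j+j'}}{q_v^{j+j'}}\le3.
\]
Hence $P_{U_v'}*P_{U_v}\le3q_v^{3rm_v}P_{L'}*P_L$ as positive measures, and the same inequality holds for their norms in the regular representation. The norm of $P_{L'}*P_L$ is at most $(e_v+1)q_v^{-e_v/2}$, by (A6).
\end{proof}

We deduce multiple mixing for the Haar measure of $X_G$; compare \cite{BEG} over number fields.

\begin{corollary}\label{cor:haar}
Let $f_i$ be tests of level $m$ and let $s_i\in T(\A)$, for $1\le i\le r$. If $d(s_i/s_j)\ge d$ for $i\ne j$, then everywhere on $X_G$
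\[
\Pi\Big(\prod_is_if_i\Big)-\prod_i\Pi(s_if_i)\ll_{r,\varepsilon}q^{3r\deg m-(2^{1-r}-\varepsilon)d}.
\]
\end{corollary}

\begin{proof}
This is trivial for $r=1$. By (A2), Lemma \ref{lem:decay} applies to the $s_i$, and the edges between $s_1$ and $s_2$, weighted by $\deg v$, number at least $d$. Each such edge induces one of the $2^{r-2}$ partitions separating $1$ from $2$. So some partition has $d'=\sum e_v\deg v\ge2^{2-r}d$. For this partition the bound in the lemma is $\ll_\varepsilon q^{3r\deg m-(1/2-\varepsilon)d'}$. Now apply induction to its two parts.
\end{proof}

\subsection{The averaging operator}

Fix $r\ge1$ and $0<\theta\le1/4$, and put
\[
\eta=\theta/(200r^2).
\]
Constants may now depend on $r$ and $\theta$. Let $n_0=\lceil3\log_qg\rceil$, and let $S$ be a split divisor consisting of $|S|=\lfloor\eta g/n_0\rfloor$ places of degree $n_0$. Let $\mathcal A\subset T(\A)$ be the set of the $2^{|S|}$ elements $t_{\mathfrak s}$ with $0\le\mathfrak s\le S$. Given tests $f_1,\dots,f_j$, define
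\[
H(x_1,\dots,x_j)=\frac1{|\mathcal A|}\sum_{a\in\mathcal A}\prod_{i=1}^jf_i(x_ia).
\]

\begin{theorem}\label{thm:avg}
For $1\le j\le r$ there is $c_j>0$ such that the following holds for large $g$. Let $f_1,\dots,f_j$ be tests of level $m$, where $m$ is disjoint from $\pi_*S$ and $\deg m\le(r+1-j)\eta g$. Suppose that $\Pi f_j=0$. Let $s_1,\dots,s_j\in T(\A)$ satisfy $d(s_i/s_{i'})\ge\theta g$ for $i\neq i'$. Then
\[
\int_{X_T}|H(ts_1,\dots,ts_j)|\,dt\le q^{-c_jg/\log g}.
\]
\end{theorem}

We argue by induction on $j$, with the following notation at each step. By (A3), $H$ has level $N=m+\pi_*S$ in each variable, and $\deg N\le2r\eta g\le g/400$. For a small constant $\lambda>0$, to be chosen depending on $j$, put
\[
h=\lfloor\lambda g/\log g\rfloor,\qquad Q=q^h,\qquad\tau=Q^{-\theta/25}\ge Q^{-1/100}.
\]
It suffices to show that $|H(ts_1,\dots,ts_j)|\ge\tau$ only on a set of measure less than $8\tau$.

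Let $\cP$ be the set of split places of degree $h$ which do not lie over $N$. It is stable under the involution, and $|\cP|\ge Q/2h$ by Lemma \ref{lem:basic}(2). We write $p$ for the place of $Y$ below $\fp\in\cP$. Choose an even integer $J$ with
\[
0.88g\le Jh\le0.9g.
\]
Then $J=O(\log g)$, so $J!\,(8h)^J\la1$ and $2J\le\tau|\cP|$. Call $\mathbf p=(\fp_1,\dots,\fp_J)\in\cP^J$ \emph{admissible} if $\fn=\sum\fp_i$ is a split divisor.

\subsection{One factor}

\begin{lemma}\label{lem:transfer}
Let $\fn$ be a split divisor of degree $n\le g$. If $\Omega\subset X_G$ is right invariant under $K_0(\fn)$, then $\nu(\Omega\cap X_T)\la\mu(\Omega)^{1/2}$.
\end{lemma}

\begin{proof}
For $x\in X_G/K_0(\fn)$, put $\Aut x=G(k)\cap xK_0(\fn)x^{-1}$. Then $\mu(x)\asymp[K:K_0(\fn)]^{-1}|\Aut x|^{-1}$, and $[K:K_0(\fn)]\la q^n$. By (A4) and Proposition \ref{prop:linnik},
\[
\sum_x\nu(x)^2|\Aut x|\la|\Gamma|^{-2}q^{2g-n}\la q^{-n}.
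\]
So $\sum_x\nu(x)^2/\mu(x)\la1$, and we conclude by Cauchy--Schwarz.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:avg} for $j=1$]
We may take $s_1=1$. If $a,a'\in\mathcal A$ differ at $i$ places, Lemma \ref{lem:decay} gives $|\Pi(af_1\cdot a'f_1)|\le(6q^{-n_0/2})^i\le2^{-i}$. Averaging, $\Pi(H^2)\le(3/4)^{|S|}$. Since $|S|\asymp g/\log g$, we can choose $\lambda$ so that this is at most $Q^{-2}$. Then the set $B=\{x\in X_G:|H(x)|\ge\tau\}$ satisfies $\Pi1_B\le1/Q$.

By Cauchy--Schwarz, $\|\Pi(1_B\psi)\|_2\le Q^{-1/2}\|\psi\|_2$ for every $\psi$. For $\fp\in\cP$, the Hecke operator $T_p=P_{K_p}t_\fp P_{K_p}$ has norm at most $1$, and at most $2Q^{-1/2}$ on $\ker\Pi$ by (A6). Regarding $1_B$ as a multiplication operator, we get $\|T_p1_B\|\le3Q^{-1/2}$.

For admissible $\mathbf p$, put
\[
\Omega_{\mathbf p}=\{x\in X_G:\ xt_{\fp_1}\cdots t_{\fp_i}\in B\text{ for }i=2,4,\dots,J\}.
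\]
The $p_i$ are distinct and $B$ is invariant under each $K_{p_i}$. Averaging over $K_{p_J},\dots,K_{p_1}$ in turn therefore gives
\[
\mu(\Omega_{\mathbf p})=\big\langle(T_{p_1}T_{p_2}1_B)\cdots(T_{p_{J-1}}T_{p_J}1_B)1,\,1\big\rangle\le(3Q^{-1/2})^{J/2}\la q^{-0.22g}.
\]
The set $\Omega_{\mathbf p}$ is invariant under $K(N)\cap K_0(\fn)$, so $\mu(\Omega_{\mathbf p}K_0(\fn))\le q^{3\deg N}\mu(\Omega_{\mathbf p})\la q^{-0.2g}$. By Lemma \ref{lem:transfer},
\begin{equation}\label{eq:walk}
\nu(\Omega_{\mathbf p}\cap X_T)\la q^{-g/10}.
\end{equation}

Suppose that $\nu(B\cap X_T)\ge8\tau$. Let $V$ be the finite group $X_T/(T(\A)\cap K(N))$. Form a bipartite multigraph whose left vertices are the points of $V$ lying in $B$, and whose right vertices are all the points of $V$. For each $\fp\in\cP$, join the left vertex $t$ to the right vertex $tt_\fp$ by an edge labelled $\fp$. There are at least $8\tau|V||\cP|$ edges, and each label occurs at most once at each vertex.

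Repeatedly delete vertices of degree less than $2\tau|\cP|$. This removes at most $4\tau|V||\cP|$ edges, so at least $4\tau|V|$ left vertices survive. From each of them start at least $(2\tau|\cP|-2J)^J\ge(\tau|\cP|)^J$ walks of length $J$ whose labels lie over distinct places of $Y$. A step from right to left multiplies by $t_\fp^{-1}=t_{\bar\fp}$. So each walk exhibits its starting point as an element of some $\Omega_{\mathbf p}$, and different walks from one point give different $\mathbf p$. Hence some admissible $\mathbf p$ has
\[
\nu(\Omega_{\mathbf p}\cap X_T)\ge\tau^{J+1}\ge q^{-g/100}.
\]
This contradicts \eqref{eq:walk}.
\end{proof}

\subsection{Several factors}

Let $j\ge2$, assume Theorem \ref{thm:avg} for $j-1$, and take $\lambda=c_{j-1}/3r$. Write $\mathbf x(t)=(ts_1,\dots,ts_j)$. For $\fp\in\cP$, let $W_p\subset G(k_p)$ represent the $Q+1$ neighbours of the vertex $K_p$. For $\mathbf x\in X_G^j$ define the list
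\[
\Lambda_p(\mathbf x)=\big\{(w_1,w_j)\in W_p^2:\ |H(x_1w_1,\dots,x_jw_j)|\ge\tau\text{ for some }w_2,\dots,w_{j-1}\in W_p\big\}.
\]
Its cardinality is unchanged if the $x_i$ are multiplied on the right by elements of $K(N)$, since these only permute the neighbours.

\begin{lemma}\label{lem:list}
For each $\fp\in\cP$, we have $|\Lambda_p(\mathbf x(t))|\le4Q/\tau^2$ outside a set of $t$ of measure at most $\tau$.
\end{lemma}

\begin{proof}
Give $\mathcal A$ its uniform probability measure. For $\mathbf w=(w_2,\dots,w_j)\in W_p^{j-1}$, define a function on $\mathcal A$ by $U_{\mathbf w}(a)=\prod_{i\ge2}f_i(ts_iw_ia)$. The elements of $\mathcal A$ commute with those of $W_p$, so
\[
\langle U_{\mathbf w},U_{\mathbf w'}\rangle=\frac1{|\mathcal A|}\sum_a\prod_{i\ge2}\phi_i(ts_ia),\qquad\phi_i=w_if_i\cdot w_i'f_i.
\]
The $\phi_i$ are tests of level $m+p$, and $\deg p\le\eta g$. Suppose $w_j\ne w_j'$. These vertices are at distance two and $\Pi f_j=0$, so Lemma \ref{lem:decay} gives $|\Pi\phi_j|\le9/Q$. Apply the inductive hypothesis to $\phi_2,\dots,\phi_{j-1},(\phi_j-\Pi\phi_j)/2$, followed by Markov's inequality. We find that
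\[
|\langle U_{\mathbf w},U_{\mathbf w'}\rangle|\le10/Q\le\tau^2/2
\]
outside a set of $t$ of measure at most $2Q^{1-3r}$. The union of these sets over the at most $(Q+1)^{2r-2}$ pairs has measure at most $1/Q\le\tau$.

Fix $t$ outside this union, and fix $w_1$. The value of $H$ at $(ts_iw_i)_i$ is $\langle U,U_{\mathbf w}\rangle$, where $U(a)=f_1(ts_1w_1a)$ has norm at most one. Suppose $|\langle U,U_{\mathbf w}\rangle|\ge\tau$ for $\ell$ tuples $\mathbf w$ with distinct last entries. With suitable signs,
\[
\ell^2\tau^2\le\Big\|\sum\pm U_{\mathbf w}\Big\|^2\le\ell+\ell^2\tau^2/2,
\]
so $\ell\le2/\tau^2$. (This is the argument for the Johnson bound in coding theory.) Now sum over the $Q+1$ values of $w_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:avg} for $j\ge2$]
Suppose that $|H(\mathbf x(t))|\ge\tau$ on a set of measure at least $8\tau$. Call $\fp\in\cP$ \emph{good} for $t$ if
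\[
|H(\mathbf x(tt_\fp))|\ge\tau\qquad\text{and}\qquad|\Lambda_p(\mathbf x(t))|\le4Q/\tau^2.
\]
By the invariance of $\nu$ and Lemma \ref{lem:list}, each $\fp$ is good for a set of $t$ of measure at least $7\tau$. For admissible $\mathbf p$, let $\Omega_{\mathbf p}$ now denote the set of $t\in X_T$ for which every $\fp_i$ is good. A point with $\ell$ good places lies in at least $\max(\ell-2J,0)^J$ of these sets. By Jensen's inequality $\sum_{\mathbf p}\nu(\Omega_{\mathbf p})\ge(\tau|\cP|)^J$, and so by Cauchy--Schwarz
\begin{equation}\label{eq:good}
\sum_{\mathbf p}\nu(\Omega_{\mathbf p})^2\ge\tau^{2J}|\cP|^J.
\end{equation}

Choose a base point in each $K(N)$-orbit on $X_G$. Write, measurably in $t$,
\[
ts_i=\sigma_i(t)\kappa_i(t),\qquad\sigma_i(t)\text{ a base point},\quad\kappa_i(t)\in K(N).
\]
By (A1) and (A3), the number $\Sigma$ of values taken by $\sigma(t)=(\sigma_i(t))_i$ satisfies
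\[
\Sigma\ll(gq^{3\deg N})^r\la q^{0.03\theta g}.
\]
For $\fp\in\cP$, let $w_{i,\fp}(t)\in W_p$ represent the vertex $\kappa_i(t)_p\,t_\fp K_p$. Since $p$ does not occur in $N$, we have $tt_\fp s_i\in\sigma_i(t)w_{i,\fp}(t)K(N)$. Therefore, if $\fp$ is good for $t$, then
\[
(w_{1,\fp}(t),w_{j,\fp}(t))\in\Lambda_p(\sigma(t)),\qquad|\Lambda_p(\sigma(t))|\le4Q/\tau^2.
\]

Fix an admissible $\mathbf p$. Label $t\in\Omega_{\mathbf p}$ by $\sigma(t)$ together with the pairs $(w_{1,\fp}(t),w_{j,\fp}(t))$ for $\fp$ in $\mathbf p$. At most $\Sigma\cdot(4Q/\tau^2)^J$ labels occur. If $t$ and $t'$ have the same label, then $\kappa_i(t)^{-1}\kappa_i(t')\in K_0(\fn)$ for $i=1$ and $i=j$. By (A4), the classes of $ts_i$ and $t's_i$ in $\Gamma$ are then $\fn$-close for both these values of $i$.

Let $P(\fn)$ be the probability of this last event, for independent $t,t'$ with law $\nu$. By Cauchy--Schwarz over the labels, and then \eqref{eq:good},
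\[
\sum_{\mathbf p}P(\fn)\ge\sum_{\mathbf p}\frac{\nu(\Omega_{\mathbf p})^2}{\Sigma\cdot(4Q/\tau^2)^J}\ge\frac{\tau^{4J}}{\Sigma\cdot(8h)^J}.
\]
As $\tau^{4J}\ge q^{-0.16\theta g}$, this gives $q^{-0.19\theta g}\la\sum_{\mathbf p}P(\fn)$.

On the other hand, each $\fn$ comes from $J!$ tuples $\mathbf p$, and its degree lies between $0.88g$ and $0.9g$. Theorem \ref{thm:count}, with $M$ representing the class of $s_j/s_1$, gives
\[
\sum_{\mathbf p}P(\fn)\la|\Gamma|^{-2}\big(q^{1.9g}+q^{2g-\theta g/4}\big)\la q^{-0.25\theta g}.
\]
For large $g$ this is a contradiction.
\end{proof}

\section{Equidistribution}\label{sec:eq}

The results of the introduction are trivial for bounded $g$, so we continue to take $g$ large. We first treat widely separated shifts.

\begin{proposition}\label{prop:sep}
Let $r\ge1$ and $0<\theta\le1/4$. There is $c>0$ such that, if $d(s_i/s_j)\ge\theta g$ for $i\ne j$ and $f_1,\dots,f_r$ are tests of level $m$ with $\deg m\le\theta g/(200r^2)$, then
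\[
\int_{X_T}\prod_if_i(ts_i)\,dt=\int_{X_G}\prod_i\Pi(s_if_i)\,d\mu+O(q^{-cg/\log g}).
\]
\end{proposition}

\begin{proof}
By Lemma \ref{lem:basic}(2) we can choose $S$ with $\pi_*S$ disjoint from $m$. Since $\mathcal A\subset T(\A)$, the left side equals $\int H(ts_1,\dots,ts_r)\,dt$. By Theorem \ref{thm:avg} and symmetry, it is $O(q^{-cg/\log g})$ whenever one of the $f_i$ lies in $\ker\Pi$. So we may replace the $f_i$ by the $\Pi f_i$, one at a time. The integrand then factors through $\mathcal C_m$, and by (A5) both $\nu$ and $\mu$ map to the uniform measure on this group.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:adelic}]
Put $\theta_0=1/4$ and $\theta_{j+1}=\theta_j/(400r^3)$. For some $j\le\binom r2$, no distance $d(s_i/s_{i'})$ lies in $[\theta_{j+1}g,\theta_jg)$. By subadditivity, $d(s_i/s_{i'})<\theta_{j+1}g$ is then an equivalence relation on the indices. In each class $I$ choose one element $s_I$. These elements have mutual distances at least $\theta_jg$.

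Multiplying an $s_i$ by an element of $T(k)$ changes neither integral in the theorem. So for $i\in I$ we may assume that $s_i=s_Iu_i$, where $u_i$ is represented by an idele whose divisor is effective of degree less than $\theta_{j+1}g$. By (A2) and (A3), the functions $F_I=\prod_{i\in I}u_if_i$ are tests of a common level, of degree at most $\deg m+r\theta_{j+1}g$. If $c$ is small, this is at most $\theta_jg/(200r^2)$. Proposition \ref{prop:sep} now gives
\[
\int_{X_T}\prod_if_i(ts_i)\,dt=\int_{X_T}\prod_IF_I(ts_I)\,dt=\int_{X_G}\prod_I\Pi\Big(\prod_{i\in I}s_if_i\Big)d\mu+O(q^{-cg/\log g}).
\]
Apply Corollary \ref{cor:haar} to each class $I$.
\end{proof}

To pass to total variation we use the following. If $\alpha,\beta$ are probability measures on a countable set and $\mathcal Z$ is a finite subset, then
\begin{equation}\label{eq:tv}
\|\alpha-\beta\|\le2\sum_{z\in\mathcal Z}|\alpha(z)-\beta(z)|+2\beta(\mathcal Z^c).
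\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:bun}]
Apply Theorem \ref{thm:adelic} with $m=0$, with $s_i$ in the class $M_i$, and with the $f_i$ indicator functions of points of $\Bun_2(Y)$. The two integrals are the masses which $\mu_{C,\mathbf M}$ and $\mu^{\rm ind}_{\mathbf M}$ give to a point. The marginals of $\mu^{\rm ind}_{\mathbf M}$ are the natural measure. So by (A1) there is a set $\mathcal Z$ of $O((d+1)^r)$ points whose complement has $\mu^{\rm ind}_{\mathbf M}$-measure $O(q^{-d})$. Now use \eqref{eq:tv}. As $d\le g+1$, the factor $(d+1)^r$ is absorbed by adjusting $c$ and $\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pair}]
Let $u$ be an idele with divisor $\bar D$, so that its class in $\Gamma$ is $M$. By minimality, $D$ contains no nonzero effective pullback, so $\dist(u)=\pi_*D$ by (A2). For tests $f_1,f_2$ of level $0$, the function $F=f_1\cdot uf_2$ is a test of level $\pi_*D$, and
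\[
\mu_{C,(\oO,M)}(f_1\otimes f_2)=\int_{X_T}F\,d\nu,\qquad\mu_{\pi_*D}(f_1\otimes f_2)=\int_{X_G}F\,d\mu.
\]
If $\deg D\le g/800$, these differ by $O(q^{-cg/\log g})$, by Proposition \ref{prop:sep} with $r=1$ and $\theta=1/4$. Otherwise both are within $O(q^{-cg/\log g})$ of $\int\Pi f_1\cdot\Pi(uf_2)\,d\mu$, by Theorem \ref{thm:adelic} and Corollary \ref{cor:haar} respectively. Finally apply \eqref{eq:tv} with $\beta=\mu_{C,(\oO,M)}$ and $\mathcal Z$ its support, which has $O(g^2)$ points by (A1).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:conj}]
If $d(L_i)\to\infty$, pass to a subsequence on which $\deg L_i$ has constant parity, and apply Theorem \ref{thm:bun}. Otherwise, along a subsequence the $L_i$ have minimal effective representatives $D_i$ of bounded degree. Along a further subsequence $\pi_*D_i$ is constant, and Theorem \ref{thm:pair} applies.
\end{proof}

\appendix
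\section{Adelic background}\label{app}

\subsection{Bundles and trees}

We realize $G$ as the projective linear group of the $k$-vector space $E$. It then contains $T=(\mathrm{Res}_{E/k}\mathbb G_m)/\mathbb G_m$. We take $K_v$ to be the stabilizer of the class of the lattice $\oO_{E,v}$. A choice of basis and a right translation identify $(X_G,K,\mu)$ with the standard data, which do not depend on $C$. The lattices $x_v\oO_{E,v}$ define the bundle attached to $x\in G(\A)$. An idele $t$ of $E$ gives the bundle $\pi_*\oO_C(-\dv t)$, and $t\mapsto[-\dv t]$ identifies $X_T/(T(\A)\cap K)$ with $\Gamma$. See \cite[Appendix A]{ST}.

\vspace{2mm}\noindent{\bf (A1)} The instability of a rank two bundle $V$ is the maximum of $2\deg\mathcal N-\deg V$ over its line subbundles $\mathcal N$. Finitely many points of $\Bun_2(Y)$ have instability at most $2g_Y$. A bundle of instability $n>2g_Y$ is split and has $\gg q^n$ automorphisms. So $O(n+1)$ points have instability at most $n$, and the rest have measure $O(q^{-n})$. By adjunction, $\pi_*L$ has instability at most $\frac12\deg\Delta$. Thus $X_T$ meets $O(g)$ orbits of $K$.

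\vspace{2mm}\noindent{\bf (A2)} The set $G(k_v)/K_v$ is the vertex set of the $(q_v+1)$-regular tree. The $T(k_v)$-orbit of $K_v$ is a geodesic, an edge or a vertex, according as $v$ is split, ramified or inert. For $u\in G(\A)$, let $\dist(u)$ be the divisor on $Y$ whose coefficient at $v$ is the distance from $K_v$ to $u_vK_v$. If $u\in T(\A)$, there is a unique effective divisor $D$ which is congruent to $\dv u$ modulo pullbacks and contains no nonzero effective pullback. Then $\dist(u)=\pi_*D$. In particular $\deg\dist(u)\ge d(u)$.

\vspace{2mm}\noindent{\bf (A3)} The group $K(m)$ has index at most $q^{3\deg m}$ in $K$. Its component at $v$ is the pointwise stabilizer of the ball of radius $m_v$ about $K_v$. So if $f$ has level $m$, then $uf$ has level $m+\dist(u)$.

\vspace{2mm}\noindent{\bf (A4)} For a split place $\fp$ above $p$, let $t_\fp\in T(k_p)$ be the class of the idele which is a fixed uniformizer of $k_p$ at $\fp$ and is $1$ elsewhere. Then $t_{\bar\fp}=t_\fp^{-1}$. For a split divisor $\fn$, put $t_\fn=\prod_{\fp\le\fn}t_\fp$ and $K_0(\fn)=K\cap t_\fn Kt_\fn^{-1}$. This group contains $T(\A)\cap K$ and has index $\prod(q_p+1)$ in $K$. Let $t,t'$ be ideles with divisors $-D,-D'$. An element $\gamma\in G(k)$ satisfies $\gamma t\in t'K_0(\fn)$ exactly when it lifts to an $\fn$-match $D\to D'+\pi^*D_0$, for some divisor $D_0$ on $Y$. If $D,D'$ have degrees in $\{0,1\}$, then $\deg D_0=0$, and we can scale the lift so that $D_0\in\mathcal D$.

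\subsection{Determinants and temperedness}\mbox{}

\vspace{2mm}\noindent{\bf (A5)} The operator $\Pi$ commutes with right translations and sends tests of level $m$ to tests of level $m$. Its values on these factor through the finite group
\[
\mathcal C_m=\A^\times/k^\times\A^{\times2}\det K(m),
\]
on which $\mu$ induces the uniform measure. If $\deg m<\deg\Delta$, so does $\nu$. Indeed, on $T$ the determinant is the norm. By class field theory, the only nontrivial idele class character trivial on norms is the quadratic character of $E/k$. Its conductor is $\Delta$, whereas characters of $\mathcal C_m$ have conductor at most $m$.

\vspace{2mm}\noindent{\bf (A6)} For each $v$, the representation of $G(k_v)$ on $\ker\Pi\subset L^2(X_G)$ is tempered. That is, a finite measure on $G(k_v)$ acts on it with norm at most its norm in the regular representation. Indeed, by the spectral decomposition \cite{MW}, the image of $\Pi$ is the residual spectrum, and $\ker\Pi$ is made up of cusp forms and of representations induced from unitary characters. The latter are tempered. Cuspidal representations of $\PGL_2$ over $k$ are tempered at every place, in every characteristic, by the theorem of Drinfeld \cite{Dr}; see also \cite[Th\'eor\`eme VI.10]{La}.

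If $L,L'$ are the stabilizers of two vertices at distance $e$, the norm of $P_{L'}*P_L$ in the regular representation is that of averaging over spheres of radius $e$ in the tree. This is the value of the Harish-Chandra function,
\[
\Big(1+e\,\frac{q_v-1}{q_v+1}\Big)q_v^{-e/2}\le(e+1)q_v^{-e/2}.
\]

\end{document}
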